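# A deterministic polynomial-time approximation scheme for network unreliability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unreliability of a graph is the probability that it becomes disconnected when its edges fail independently. Karger (1995) gave a randomized approximation scheme for it, and a deterministic one when failures are sufficiently rare. We give a deterministic approximation scheme for all graphs and all failure probabilities. It achieves relative error $\varepsilon$ in time $\mathrm{poly}(\text{input length})\cdot 2^{O(\log^5(1/\varepsilon))}$. The starting point is the round-by-round pseudorandom edge sampling of Putterman, Vadhan and Zaripov.

## 1. Introduction

Let each edge $e$ of an undirected $n$-vertex graph $G$ fail independently with probability $p_e$. Write $U(G)$ for the probability that the surviving graph is disconnected, and $R(G)=1-U(G)$. Computing $U$ exactly is #P-hard [PB].

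**Previous results.** Karger [K1] gave a fully polynomial randomized approximation scheme for $U$. Later work improved its running time [HS], eventually to almost linear [CLP], and extended it to hypergraphs [Z]. Guo and Jerrum [GJ] gave such a scheme for $R$. All these algorithms are randomized.

Karger [K1] also gave a deterministic approximation scheme for small failure probabilities: roughly, when a minimum cut fails with probability at most $n^{-2-\Omega(1)}$. In that range a union bound over cuts converges. Outside it, his algorithm simulates the failures at random. To our knowledge, no deterministic subexponential-time approximation scheme was known for general instances, even for fixed $\varepsilon$. The exact value can be computed in time $2^n\mathrm{poly}(n)$ [BHKK].

**New results.** We remove the restriction on the failure probabilities.

**Theorem 1.** There is a deterministic algorithm that, given a graph $G$, rational probabilities $p_e\in[0,1]$ and $\varepsilon\in(0,1/3]$, outputs $\hat U$ with $|\hat U-U(G)|\le\varepsilon U(G)$. It runs in time
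$$\mathrm{poly}(\text{input length})\cdot 2^{O(\log^5(1/\varepsilon))}.$$

The degree of the polynomial is an absolute constant, though a large one. The running time is therefore polynomial for all $\varepsilon\ge 2^{-(\log n)^{1/5}}$, and quasi-polynomial for $\varepsilon=1/\mathrm{poly}(n)$. We do not obtain polynomial dependence on $1/\varepsilon$.

Theorem 1 combines a generator with a vertex reduction.

**Theorem 2 (generator).** For every instance and $\delta\in(0,1/2)$, one can sample in polynomial time, from $O(\log^2 n\cdot\log^3(n/\delta))$ random bits, a subgraph that is connected with probability $R(G)\pm\delta$. It is a union of independent edge samples, each $O(\log(n/\delta))$-wise independent.

**Theorem 3 (reduction).** There are constants $a\in(0,1)$ and $n_1$ with the following property. Given an instance $G$ with $n\ge n_1$ vertices, $R(G)\ge n^{-a}$ and $U(G)\ge n^{-101}$, a deterministic polynomial-time algorithm finds an instance $G'$ with at most $n/2$ vertices and a number $\beta\in(0,1]$ such that
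$$|R(G)-\beta R(G')|\le n^{-a}\,U(G).$$

**Method.** Putterman, Vadhan and Zaripov [PVZ] show that pseudorandom sampling keeps a graph connected when its minimum cut is at least a large constant times $\log n$. Their short-seed generator avoids the union bound over exponentially many cuts. It exposes edges in low-rate rounds, contracts the components found, and tracks their number, so each round needs to pass only a simple test.

We carry this idea to graphs whose connection probability is arbitrary. Tracking components under contraction shows that, in every graph, an outcome with few components almost always has little weight between them (Lemma 6). A low-rate round therefore affects connectivity through few edges, which gives Theorem 2. Lemma 6 also shows that only cuts of polylogarithmic weight influence $R$. This is the basis of Theorem 3.

## 2. Preliminaries

A *network* has a weight $w_e\ge0$ on each vertex pair $e$. The pair is *open* with probability $1-e^{-w_e}$, so $w_e=\ln(1/p_e)$. Parallel weights add. We write $G/A$ for $G$ with the vertex set $A$ contracted, and identify a vertex set with the network it induces.

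A *cut* is a nonempty proper vertex set $S$. Its weight $c(S)$ is the total weight leaving it, and it *fails* if no edge leaving it is open. We write $c_H$ for cut weights within a subnetwork $H$. Let $\Pi$ be the random partition into open components, and $w(\Pi)$ the total weight between its parts.

A network is *$\lambda$-connected* if every cut has weight at least $\lambda$. To *split at level $\lambda$* means to repeatedly divide a part along an internal cut of weight less than $\lambda$. This yields $\lambda$-connected parts. If there are $j$ of them, the weight between them is at most $j\lambda$.

**Lemma 4.**

(a) $\partial R/\partial w_e=\Pr[|\Pi|=2,\ e\text{ crosses }\Pi]$. Hence $R(w)\le R(w')$ if every cut weighs at least as much under $w'$ as under $w$.

(b) $R(tw)\ge t^{n-1}R(w)$ for $t\in[0,1]$.

(c) Let $S_1,\dots,S_j$ be pairwise disjoint cuts, $\mu=\sum_i e^{-c(S_i)}$, and $X$ the number that fail. Then $\mathbb E z^X\le e^{-(1-z^2)\mu/2}$ for $z\in[0,1]$. In particular, $\mu\le2\ln(1/R)$.

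*Proof.* (a) Differentiate $R=R(G/e)-e^{-w_e}\Pr[e\text{ is pivotal}]$. The derivative in direction $w'-w$ is then $\mathbb E[(w'-w)(\Pi);\,|\Pi|=2]\ge0$.

(b) Keep each open edge with probability $t$. A spanning tree survives with probability $t^{n-1}$, and $t(1-e^{-w_e})\le1-e^{-tw_e}$.

(c) Finner's inequality [F] gives $\mathbb E\prod f_i\le\prod(\mathbb Ef_i^2)^{1/2}$ for nonnegative functions of independent variables, provided each variable affects at most two functions. Apply it to $f_i=z^{\mathbf 1[S_i\text{ fails}]}$. The last claim is the case $z=0$. ∎

The next lemma uses Karger's cut-counting arguments [K1, K2].

**Lemma 5.**

(a) Let $T$ be a nonempty vertex set in a $\lambda$-connected network. The cuts $S$ of weight at most $j\lambda$ have at most $4(2|T|)^{4j}$ distinct *traces* $S\cap T$.

(b) Suppose a network has between $2$ and $N$ vertices and minimum cut $c_0\ge100\ln(2N)$. Then for every $x$,
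$$\sum_{S:\,c(S)\ge x}e^{-c(S)}\le e^{-0.9\max(x,c_0)}.$$
Let $Z=\frac12\sum_Se^{-c(S)}$, and let $Z'$ be the same sum restricted to $c(S)<1.2c_0$. Then both $U$ and $Z'$ lie in $[(1-e^{-c_0/20})Z,\ Z]$.

*Proof.* (a) The Nash-Williams–Tutte theorem gives a random spanning tree containing each $e$ with probability at most $2w_e/\lambda$. Each cut in question is crossed by at most $4j$ tree edges with probability at least $1/2$.

Up to complement, a cut is the symmetric difference of the rooted subtrees below its crossing edges. The traces of these subtrees form a laminar family with at most $2|T|$ members, counting the empty set. So one tree accounts for at most $2(2|T|)^{4j}$ traces. Average over the tree.

(b) We may assume $x\ge c_0$. By (a), the sum is at most
$$\sum_{i\ge0}4(2N)^{4(x/c_0+i+1)}e^{-x-ic_0}\le8e^{-0.92x}\le e^{-0.9x}.$$
Thus $Z-Z'\le e^{-1.08c_0}$, while $Z\ge e^{-c_0}$. At most $e^{0.06c_0}$ cuts have weight below $1.2c_0$. Two distinct bipartitions fail together with probability at most $e^{-1.5c_0}$, since their common refinement has at least three parts. Bonferroni's inequalities give $Z'-e^{-1.38c_0}\le U\le Z$. ∎

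Cuts can be listed deterministically in order of weight with polynomial delay [VY]. So all cuts of weight $O(\lambda)$ in a $\lambda$-connected network can be listed in polynomial time.

## 3. Few components have a light boundary

We use the continuous-time form of random contraction (compare [K1, HS]). The lemma makes no connectivity assumption.

**Lemma 6.** For every network with at most $N$ vertices, $N\ge3$, and every integer $b\ge1$,
$$\Pr\big[\,w(\Pi)>600\,(|\Pi|+b)\ln^2N\,\big]\le e^{-b}.$$

*Proof.* Open each edge at an exponential time of rate $w_e$. Let $\Pi_t$ be the component partition at time $t$, so $\Pi=\Pi_1$. Fix $k\ge1$ and put $h=24(k+b)$. We bound the probability of the event in the lemma jointly with $|\Pi|=k$.

Let $\sigma$ be the first time $t\le1$ at which
$$\sum_{S\in\Pi_t}e^{-(1-t)c(S)}\ge h,$$
or $\infty$ if there is none. Apply Lemma 4(c) with $z=1/2$ to the process remaining at time $\sigma$. This gives
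$$\Pr[\sigma\le1,\ |\Pi|=k]\le2^ke^{-3h/8}.$$

Before $\sigma$, if there are $j$ components, Jensen's inequality gives
$$(1-t)\,w(\Pi_t)\ge r_j:=\tfrac j2\ln(j/h).$$
In the time scale $s=-\ln(1-t)$, the left side is the rate at which the number of components drops by one. Hence
$$e^{hs/2}\prod_{i=3h+1}^{|\Pi_t|}\Big(1-\frac h{2r_i}\Big)^{-1}$$
is a supermartingale when stopped at $\sigma$ or when $|\Pi_t|\le3h$.

Over $3h<i\le N$ we have $h/(2r_i)\le1/3$, $\sum1/r_i\le2\ln\ln N$ and $\sum1/r_i^2\le4/(3h)$. The initial value is therefore at most $\exp(h\ln\ln N+h/3)$. By Markov's inequality, the process has stopped by time $s=2\ln\ln N+1$, except with probability $e^{-h/6}$. This time corresponds to $1-t_0=1/(e\ln^2N)$.

Now condition on $\Pi_{t_0}$, and suppose it has at most $3h$ parts. If $w(\Pi)>8eh\ln^2N$, then some union of parts of $\Pi$ has cut weight above $4eh\ln^2N$. It is also a union of parts of $\Pi_{t_0}$, and no edge leaving it opens during $(t_0,1]$. This has probability at most $2^{3h}e^{-4h}$.

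The three exceptional probabilities total at most $3e^{-4(k+b)}$, and $8eh\le600(k+b)$. Sum over $k$. ∎

**Corollary 7.** If all cut weights under $w$ and $w'$ agree within a factor $e^{\eta}$, then $U(w)+e^{-b}$ and $U(w')+e^{-b}$ agree within a factor $e^{\eta K_0}$, where $K_0=600(b+2)\ln^2N$.

*Proof.* By Lemmas 4(a) and 6,
$$-\frac{dU(tw)}{d\ln t}=\mathbb E[(tw)(\Pi);|\Pi|=2]\le K_0U(tw)+600\ln^2N\sum_{i\ge b}e^{-i}\le K_0\big(U(tw)+e^{-b}\big).$$
Integrate, and use $U(e^\eta w)\le U(w')\le U(e^{-\eta}w)$. ∎

## 4. Proof of Theorem 2

Let $N=\max(n,3)$ and $\ell=\ln(N/\delta)$. Cap all weights at $\ln(4n^2/\delta)$, which changes $R$ by at most $\delta/4$. Put $\theta=1/\lceil120000\ln^2N\rceil$. Choose $T=O(\ell\log^2N)$ so that $(1-\theta)^T\sum_ew_e\le\delta/4$.

Round $i\le T$ has weights $x^{(i)}=\theta(1-\theta)^{i-1}w$. Sample its edges $k$-wise independently, with marginals $1-e^{-x^{(i)}_e}$ rounded down to $s$ bits. Here $k$ and $s$ are sufficiently large multiples of $\lceil\ell\rceil$. A random polynomial of degree less than $k$ over $\mathbb F_{2^s}$ does this with $ks$ bits. The rounds are independent, and we output their union. The seed length is $Tks=O(\ell^3\log^2N)$.

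Hybrid $i$ consists of the first $i$ rounds and a fully independent sample with weights $(1-\theta)^iw$. Hybrid $0$ is the true distribution, and hybrid $T$ is within $\delta/4$ of the output.

Hybrids $i-1$ and $i$ differ only in how round $i$ is sampled. Rounding its marginals costs $O(n^22^{-s})$. Fix the earlier rounds and contract their edges. Expose the sample with weights $(1-\theta)^iw$, and let $\Pi$ be the resulting partition, with $j$ parts. By Lemma 6, except with probability $e^{-k}$,
$$\mu:=x^{(i)}(\Pi)\le(j+k)/100.$$
Fix such a $\Pi$, and let $A$ be the set of round-$i$ edges crossing it. Connectivity is a Boolean function $f(A)$. Under both full and $k$-wise independence, $\mathbb E\binom{|A|}k\le\mu^k/k!$.

*Case $j>2k$.* Connectivity requires $|A|\ge j-1$. Under either distribution this has probability at most $(\mu/(j-k))^k\le0.03^k$.

*Case $j\le2k$.* By Möbius inversion, $f(A)=\sum_{B\subseteq A}\hat f(B)$ with $|\hat f(B)|\le2^{|B|}$. Let $f_{<k}$ keep the terms with $|B|<k$. It has the same mean under both distributions, and equals $f$ when $|A|<k$. For $|A|\ge k>r$ we have $\binom{|A|}r\le\binom{|A|}k\binom kr$. Hence $|f-f_{<k}|\le3^k\binom{|A|}k$, whose mean is at most $(3e\mu/k)^k\le4^{-k}$.

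So the connection probabilities of consecutive hybrids differ by $O(e^{-k}+n^22^{-s})\le\delta/(2T)$. ∎

## 5. Proof of Theorem 3

We first shrink parts of the network that have a light boundary. In most of what remains, a light cut can separate only a small set. Such failures are nearly independent, so we can contract these regions and record their effect in $\beta$. This division resembles the "recursive understanding" method for cut problems [KT].

The constant $a$ is chosen last, and $n$ is large in terms of $a$. Constants in exponents written $O(a)$ do not depend on $a$. Set
$$\lambda=\tfrac1{10}\ln n,\qquad\Lambda=300\ln n,\qquad q=n^{1/10000},\qquad W=n^{2a}.$$
Lemma 6 with $b=\lceil2\Lambda\rceil$ gives $K=O(\log^3n)$ such that, in every network with at most $n$ vertices,
$$\Pr[\,|\Pi|\le12000,\ w(\Pi)>K\,]\le e^{-2\Lambda}.\tag{1}$$

Cap the weights at $\Lambda$. This changes $U$ by at most $n^{-298}$. Afterwards $R\ge n^{-a}/2$. Every cut has weight at least $R$, since $R\le1-e^{-c(S)}$.

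### 5.1 Decomposition

We use the tree cut sparsifier of Goranci, Räcke, Saranurak and Tan [GRST, Corollary 1.2]. For an unweighted graph on vertex set $V$, it gives in deterministic polynomial time a capacitated rooted tree with leaf set $V$. For each $S$, the minimum tree capacity separating $S$ from $V\setminus S$ lies between $c(S)$ and $|V|^{o(1)}c(S)$.

Each rooted subtree's leaf set has cut weight at most the capacity of the edge above it. So, up to complement, $S$ is a symmetric difference of such leaf sets with total weight $|V|^{o(1)}c(S)$.

Apply this after replacing each $e$ by $\lfloor n^3w_e\rfloor$ parallel paths of length two. Restrict the leaf sets to the original vertices and discard trivial sets. Since all cuts weigh at least $n^{-a}/2$, we obtain a laminar family $\mathcal L$ of cuts with this property:

> **(L)** Up to complement, each cut $S$ is the symmetric difference of at most $Wc(S)$ members of $\mathcal L$, each of weight at most $Wc(S)$.

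Form the inclusion tree whose nodes are $V$ and the members of $\mathcal L$ of weight at most $W^2$. Working upward, mark a node if more than $q$ of its vertices lie in no marked descendant. Then mark the root and close the marked set under least common ancestors. There are $O(n/q)$ marked nodes.

Each connected component of unmarked nodes has a top node $F$, and at most one marked node $F'$ immediately below the component. It defines a *block*: the *pendant block* $F$ if there is no such $F'$, and the *corridor* $F\setminus F'$ otherwise. Blocks are disjoint, have at most $q$ vertices, and have cut weight at most $2W^2$. There are $O(n/q)$ corridors.

The *territory* of a marked node is its vertex set minus the children that are or contain marked nodes. Territories and corridors partition $V$. The territories have total cut weight $O(W^2n/q)$. A node contains a given territory, misses it, or lies within one of its pendant blocks. So (L) implies:

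> **(B)** If $c(S)\le W$, then on each territory the indicator of $S$ is constant outside at most $W^2$ pendant blocks.

Split each block at level $\lambda$ into *pieces*. Call a block *exceptional* if it has more than $W^2$ pieces. Those pieces have average cut weight at most $2\lambda+2$. By Lemma 4(c) and Jensen's inequality, exceptional blocks contain at most $2\ln(1/R)e^{2\lambda+2}\le n^{1/4}$ pieces in total.

Remove the exceptional blocks from the territories, leaving them in the network. From now on, "piece" means a piece of a nonexceptional block. Each piece $P$ is $\lambda$-connected, with $|P|\le q$ and $c(P)\le W^3$.

### 5.2 Portals

Order $V$ so that the members of $\mathcal L$ are intervals. Divide each piece $P$ greedily into $O(W^9)$ groups that are consecutive in the induced order. Each group is either a single vertex or sends weight at most $W^{-6}$ out of $P$. Its first vertex is its *portal*. Move the end in $P$ of every edge leaving $P$ to the portal of its group. Call the result $G_1$.

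Suppose a cut $S$ splits $P$. Then $c_P(S\cap P)\ge1$, so $c(S\cap P)\le2W^3c_P(S\cap P)$. Applying (L) to $S\cap P$ shows that $S$ splits at most $4W^4c_P(S\cap P)$ groups of $P$.

Only moves within split groups affect the weight of $S$. That weight therefore changes by at most
$$4W^{-2}\sum_Pc_P(S\cap P)\le4W^{-2}c(S).$$
Corollary 7 with $b=\lceil2\Lambda\rceil$ gives
$$U(G_1)=(1\pm1/W)\,U(G).\tag{2}$$

### 5.3 Shrinking the pieces

Fix a piece $P$ with portal set $T$. List the family $\mathcal S$ of its cuts with $c_P(S)\le\Lambda$. By Lemma 5(a), they have at most $M=n^{O(a)}$ traces on $T$, with the same bound $M$ for all pieces. We shrink $P$ to at most $N_0=\lceil M^2W^3\rceil$ vertices by contracting edges and lowering weights. The edges are chosen greedily, as in the proof of Maurey's approximate Carathéodory theorem.

Let $w'$ and $c'$ denote current weights. A cut is *alive* if no contracted edge crosses it. For an alive $S\in\mathcal S$ with trace $\tau$, let $y_S$ be the vector, indexed by traces, whose only nonzero entry is
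$$(y_S)_\tau=\frac{e^{-c'(S)}}{\sum_{S'\in\mathcal S:\ S'\cap T=\tau}e^{-c_P(S')}}.$$
Let $Y$ be the sum of these vectors, and $Y(e)$ the sum over the cuts crossed by $e$. Initially $Y=\mathbf 1$. We maintain two invariants: $\|Y-\mathbf 1\|_2\le1/W$, and every remaining edge keeps at least half its original weight.

Suppose $N>N_0$ vertices remain. The total weight is at least $N\lambda/4$, and $\sum_ew'_e\|Y(e)\|_1\le2\Lambda M$. Call $e$ *safe* if $\|Y(e)\|_1\le48000M/N$. By Markov's inequality, safe edges have total weight $L\ge N\lambda/8$. Put
$$\bar Y=\sum_{e\text{ safe}}\frac{w'_e}L\,Y(e).$$
By averaging, some safe $e$ satisfies $\langle Y-\mathbf 1,\ \bar Y-Y(e)\rangle\le0$. Multiply all safe weights by $1-1/L$ and contract $e$.

Each surviving $y_S$ is multiplied by $e^{z_S}$, where $z_S$ is the safe weight crossing $S$ divided by $L$. We have $z_S\le\Lambda/L=O(1/N)$ and $\sum_S z_Sy_S=\bar Y$. The new vector is thus $Y+\bar Y-Y(e)$, up to $\ell_1$ error $O(M/N^2)$.

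It follows that $\|Y-\mathbf 1\|_2^2$ grows by $O(M^2/N^2)$. Summed over $N>N_0$, this is $O(W^{-3})$. Weights are multiplied overall by at least $1-8\ln q/\lambda>1/2$. So both invariants persist.

Call the shrunken piece $P'$. For a set $J$ of pieces, let $G_J$ be $G_1$ with the pieces in $J$ shrunk. Let $G_2$ be the result of shrinking all of them.

**Lemma 8.** $U(G_2)=(1\pm O(K/W))\,U(G_1)$.

*Proof.* Put $I_P(J)=U(G_J)-U(G_J/P)$. Condition on all edges not inside $P$, in an outcome where $G_J/P$ is connected. Their open paths define an equivalence relation $\sim$ on $T$. The conditional probability of disconnection is $u=U(P/{\sim})$ before shrinking $P$, and $u'=U(P'/{\sim})$ after.

Both quotients are $\lambda/2$-connected and have at most $q$ vertices. By Lemma 5(b), $u$ and $u'$ equal the corresponding sums $Z$ up to relative error $n^{-1/400}\le1/W$. These sums range over cuts whose trace is a union of $\sim$-classes. Cuts outside $\mathcal S$ contribute at most $e^{-0.45\Lambda}=n^{-135}$ to each. The invariant on $Y$ now gives
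$$|u-u'|\le O(1/W)\min(u,u')+O(n^{-135}).$$
Averaging,
$$|U(G_{J\cup\{P\}})-U(G_{J\setminus\{P\}})|\le O(1/W)\,I_P(J)+O(n^{-135}).$$

On the event counted by $I_P(J)$, every component meets $P$, and $\Pi$ splits $P$. If also $|\Pi|>12000$, the open edges inside the piece form more than $12000$ components. Some internal cut of weight at least $12000\lambda/8=\Lambda/2$ then fails, which has probability at most $n^{-135}$. Otherwise, outside the event in (1), we have $w(\Pi)\le K$, so $\Pi$ splits at most $K$ pieces. Hence
$$\sum_PI_P(J)\le K\,U(G_J)+n^{-133}.$$

Let $\phi(z)=\mathbb E\,U(G_J)$, where $J$ contains each piece independently with probability $z$. The last two bounds give $|\phi'|\le O(K/W)\phi+n^{-132}$. Integrate over $[0,1]$ and use $U(G_1)\ge n^{-102}$. ∎

In particular $R(G_2)\ge n^{-a}/2$. Put $\nu=W^4N_0=n^{O(a)}$. A cut of $G_2$ of weight at most $K$ lifts to a cut of $G$ of weight at most $3K\le W$. So (B) gives:

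> **(S)** Every cut of $G_2$ of weight at most $K$ has, within each territory, at most $\nu$ vertices on one of its sides.

The number of vertices outside the territories and the total cut weight of the territories are both at most some $B=n^{1+O(a)}/q$. We take $B\ge n^{1/4}$.

### 5.4 Cores and their small cuts

We now work in $G_2$. Split the territories at level $\lambda$ into *cores*. There are at most $B$ cores. Otherwise their average cut weight would be at most $2\lambda+1$, and Lemma 4(c) would bound their number by $n^{1/4}$. Their total cut weight is at most $(2\lambda+1)B$.

Fix a core $H$ with more than $\nu$ vertices. Call a nonempty $S\subseteq H$ *small* if $|S|\le\nu$. Put $t=400\ln(2\nu)/\lambda$, so that $a\le t=O(a)$.

**Lemma 9.** For every $v\in H$,
$$\sum_{\text{small }S\ni v}R(S)\,e^{-2t\,c_H(S)}\le1.$$

*Proof.* Split a small $S$ at level $\lambda/4$ into $j$ parts. Each has cut weight at least $\lambda$ in $H$. So $j\lambda\le c_H(S)+j\lambda/2$, that is, $j\le2c_H(S)/\lambda$.

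Now use weights $tw$. Each part is $100\ln(2\nu)$-connected, so it is connected with probability at least $1/2$. Independently, by Lemma 4(b), the quotient of $S$ by its parts is connected with probability at least $t^jR(S)$. Thus $S$ is connected with probability at least $(t/2)^jR(S)\ge e^{-tc_H(S)}R(S)$, for large $n$.

Each summand is therefore at most the probability that $S$ is the component of $v$ in $H$ under weights $tw$. These events are disjoint. ∎

For $v\in H$ define
$$x_v=\min\Big(\Lambda,\ \min_{\text{small }S\ni v}c_H(S)\Big),\qquad m_v=e^{-x_v},$$
$$\mathcal N_v=\{\text{small }S\ni v:\ c_H(S)\le x_v+\lambda/2\}.$$
These are computable by listing cuts, and $e^{-\Lambda}\le m_v\le n^{-1/10}$.

Let $C_v$ be the component of $v$ under the open edges inside $H$. Since $\Pr[C_v=S]=R(S)e^{-c_H(S)}$, Lemma 9 gives
$$\Pr[C_v\text{ small}]\le n^{O(a)}m_v,\qquad\Pr[C_v\text{ small},\ C_v\notin\mathcal N_v]\le n^{-1/20+O(a)}m_v.\tag{3}$$

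Suppose $S\in\mathcal N_v$ is partitioned into nonempty sets $S_1\ni v$ and $S_2$. Twice the weight between them is $c_H(S_1)+c_H(S_2)-c_H(S)\ge\lambda/2$. So $S$ is $\lambda/4$-connected, and Lemma 5(b) gives
$$U(S)\le n^{-1/50}.\tag{4}$$
By (4) and Lemma 9, each vertex lies in at most $2e^{2t(\Lambda+\lambda)}=n^{O(a)}$ members of $\bigcup_v\mathcal N_v$.

From now on, $\gamma$ denotes a bound of the form $n^{O(a)}q^{-1/2}$, which may change from line to line.

A vertex of $H$ is *exposed* if it sends weight more than $q^{-1/2}$ out of $H$. A vertex $v$ is *interior* if no member of $\mathcal N_v$ contains an exposed vertex. Cores of size at most $\nu$ have no interior vertices, by convention. A core is *large* if it has at least $\sqrt q$ interior vertices.

There are at most $\gamma n$ exposed vertices. Each makes at most $n^{O(a)}$ vertices non-interior. Cores that are not large contain at most $B\sqrt q$ interior vertices in total. Hence
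$$\text{all but }\gamma n\text{ vertices of }G_2\text{ are interior vertices of large cores.}\tag{5}$$

We also have, summing over all cores,
$$\sum_{v\text{ interior}}m_v\le n^{O(a)}\,U(G_2).\tag{6}$$
Indeed, vertices with $x_v=\Lambda$ contribute at most $n^{-299}$. For each other interior $v$, choose a small $S_v\ni v$ attaining $x_v$. Its cut weight in $G_2$ is at most $x_v+1$, and it meets $S_{v'}$ for only $n^{O(a)}$ vertices $v'$. Select disjoint sets $S_v$ greedily in decreasing order of $m_v$. This retains an $n^{-O(a)}$ fraction of the sum. Lemma 4(c) and $\ln(1/R)\le U/R\le2n^aU$ now give (6).

### 5.5 Contracting the interiors

We process the large cores in turn and contract the interior of each to one vertex. The result is $G'$.

Let $H$ be the current core and $G^\circ$ the current network. Earlier contractions leave $H$ unchanged, and every cut of $G^\circ$ is a cut of $G_2$. So (S) still applies. List the interior vertices of $H$ as $v_1,v_2,\dots$ in increasing order of $m_v$. For $v_1\in A\subseteq H$ and $v\in H\setminus A$, write $A+v=A\cup\{v\}$ and put
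$$Q(A)=R(G^\circ/A),\qquad g(v,A)=Q(A+v)-Q(A).$$

The quantity $g(v,A)$ is the probability that $G^\circ/A$ has exactly two components and they separate $v$ from $A$. By (1) and (S), except with probability $e^{-2\Lambda}\le m_v/n$, this event forces $C_v$ or $C_{v_1}$ to be small. So by (3),
$$0\le g(v,A)\le n^{O(a)}(m_v+m_{v_1})\le n^{-1/20}.\tag{7}$$

**Lemma 10.** Suppose $|A|>\nu$ and $v$ is interior. Let
$$\rho(v,A)=\sum_{S\in\mathcal N_v:\ S\cap A=\emptyset}e^{-c_H(S)}.$$
Then $0\le\rho(v,A)<1$ and
$$\big|Q(A)-(1-\rho(v,A))\,Q(A+v)\big|\le\gamma m_v.$$

*Proof.* First, $\rho(v,A)\le|\mathcal N_v|m_v\le n^{O(a)}m_v<1$.

Replace each edge by two opposite arcs, independently open with the edge's probability. The set reachable from a given vertex set then has the same law as in the undirected model, because a search examines each edge in at most one direction [B]. The same holds for the set that can reach it. Thus $g(v,A)=\Pr[\mathcal E]$, where $\mathcal E$ is the event that every vertex reaches $A+v$ but $v$ does not reach $A$.

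Let $X$ be the set of vertices that do not reach $A$. For $S\ni v$ disjoint from $A$,
$$\Pr[\mathcal E,\ X=S]=R(S)\,e^{-c(S)}\,R\big((G^\circ-S)/A\big).$$
This is the probability that the undirected components of $G^\circ/A$ are $S$ and its complement. Since $|A|>\nu$, (1) and (S) give $\Pr[\mathcal E,\ |X\cap H|>\nu]\le e^{-2\Lambda}$.

Let $D$ be the set reachable from $v$, and $D_H$ the set reachable using only arcs inside $H$. On $\mathcal E$ we have $D_H\subseteq X\cap H$. Also, $D_H$ has the law of $C_v$. Given $D_H=S\in\mathcal N_v$, an open arc leaves $H$ from $S$ with probability at most $\nu q^{-1/2}$, and otherwise $D=D_H$. By (3),
$$\Pr[\mathcal E,\ D\notin\mathcal N_v]\le\gamma m_v.$$

On $\mathcal E$, the set $D$ avoids $A$, and all its vertices reach $v$. So for $S\in\mathcal N_v$ disjoint from $A$,
$$\Pr[\mathcal E,\ D=S]=\Pr[S\text{ is strongly connected}]\cdot e^{-c(S)}\cdot Q(A\cup S).$$
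The three factors concern disjoint sets of arcs: those inside $S$, those leaving $S$, and those with tails outside $A\cup S$. We estimate them as follows.

- The first is at least $1-2U(S)\ge1-2n^{-1/50}$, by (4).
- The second is $(1\pm\nu q^{-1/2})e^{-c_H(S)}$, since $v$ is interior.
- The third is $Q(A+v)\pm\nu n^{-1/20}$, by repeated use of (7).

Summing over $S$ gives $g(v,A)=\rho(v,A)Q(A+v)\pm\gamma m_v$, which is the claim. ∎

Let $A_i=\{v_1,\dots,v_i\}$, so $Q(A_1)=R(G^\circ)$. The first $\nu+1$ vertices have the smallest values $m_v$ among at least $\sqrt q$ vertices (round $\nu$ up to an integer). So (7) gives
$$|Q(A_1)-Q(A_{\nu+1})|\le\gamma\sum_im_{v_i}.$$
For every later vertex $v_i$, apply Lemma 10 and record the factor $1-\rho(v_i,A_{i-1})$.

Let $\beta$ be the product of the recorded factors over all large cores. The factors lie in $(0,1]$, so the errors add. By (6),
$$|R(G_2)-\beta R(G')|\le\gamma\,U(G_2).$$
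By (5), $G'$ has at most $\gamma n$ vertices.

Choose $a$ small enough that the preceding estimates hold and $\gamma\le n^{-2a}$. Together with (2) and Lemma 8, the total error is at most $n^{-2a+o(1)}U(G)\le n^{-a}U(G)$. Every step takes polynomial time. This proves Theorem 3. ∎

## 6. Proof of Theorem 1

Contract the edges with $p_e=0$ and delete those with $p_e=1$. We may assume that the remaining graph is connected and has at least two vertices.

**The algorithm under a promise.** Suppose $R(G)\ge\varepsilon/12$. We obtain relative error $\varepsilon/4$. Let $N=\lceil(C/\varepsilon)^{1/a}\rceil$ for a sufficiently large constant $C$. Maintain a network $H$ and a scalar $\alpha$, initially $G$ and $1$, and put
$$u=1-\alpha R(H)=1-\alpha+\alpha U(H).$$
Let $h$ be the number of vertices of $H$, and $N'=\max(h,N)$. Repeat the following.

1. If $h=1$, then $U(H)=0$; stop. If $H$ is $100\ln(2N')$-connected, estimate $U(H)$ by $Z'$ and stop. By Lemma 5(b), the relative error is $O(N^{-5})$.
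2. Otherwise a minimum cut shows that $U(H)\ge(2N')^{-100}\ge(N')^{-101}$. If $h\le N$, enumerate the seeds of Theorem 2 with $\delta=N^{-102}$ and stop. This gives relative error $1/N$ in time $2^{O(\log^5N)}$.
3. If $h>N$, apply Theorem 3 and replace $(H,\alpha)$ by $(H',\alpha\beta)$.

Step 3 changes $u$ by at most $h^{-a}\alpha U(H)\le h^{-a}u$. Since $h$ at least halves each time, these relative errors sum to at most $N^{-a}/(1-2^{-a})\le\varepsilon/100$. In particular, throughout the run,
$$R(H)\ge1-u\ge\varepsilon/12-\varepsilon/100\ge N^{-a}.$$
So the hypotheses of Theorem 3 hold at every call. Substituting the final estimate of $U(H)$ into $1-\alpha+\alpha U(H)$ gives $U(G)$ within relative error $\varepsilon/4$.

**Removing the promise.** Choose $z\ge1$ so that $zw$ is $100\ln(2n)$-connected. Then $R(zw)\ge1/2$, and $\log z$ is polynomial in the input length. Run the algorithm above on $zw$ to get an estimate $\hat U$.

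- If $z=1$, output $\hat U$.
- Otherwise, if $1-\hat U<\varepsilon/2$, then $R(w)\le R(zw)\le3\varepsilon/4$. Output $1$, which has relative error at most $\varepsilon$.
- Otherwise $R(zw)\ge\varepsilon/4$. Replace $z$ by $\max(1,(1-1/n)z)$ and repeat. By Lemma 4(b), the new reliability is at least $\varepsilon/(4e)\ge\varepsilon/12$, so the promise holds again.

There are polynomially many calls.

**Precision.** Lemma 4(a) gives $|\partial U/\partial w_e|\le U$. So changing the weights by a total of $\zeta$ changes $U$ by a factor of at most $e^\zeta$. We round weights after each operation to polynomially many bits, compute logarithms and exponentials to that relative precision, and use rational approximations to the parameters. The greedy inequality in Section 5.3 is needed only up to an additive $O(M^2/N^2)$, in the notation of that section. The stated error bounds absorb all these roundings. The bit complexity is therefore $\mathrm{poly}(\text{input length})\cdot2^{O(\log^5(1/\varepsilon))}$. ∎
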